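# Exact zeta functions for Sinai billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zeta functions and traces belonging to the weights $|\Lambda|^\tau$ for an arbitrary Sinai billiard on the torus, with finite or infinite horizon. For $0<\tau\le1$ we prove that the zeta function continues analytically beyond its leading zero, which is simple and alone on its vertical line. This gives the asymptotics of the trace and the prime orbit theorem $\pi(t)\sim e^{ht}/ht$. For finite horizon we also obtain the sum rule at $\tau=0$ and an exponential error term for the periodic points of the collision map. For the billiard with one disk we prove that there is a phase transition at $\tau=0$ and determine the small-disk limit of $h$.

## 1 Introduction

Periodic orbit theory is well understood for systems with a finite symbolic dynamics. In a Sinai billiard, tangential collisions forbid itineraries of every length, and free flights may be arbitrarily long.

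Dahlqvist [1] approached this problem by treating successive flights as independent (the BER approximation). For the weights $|\Lambda|^\tau$ he found an isolated leading zero when $\tau>0$, hence an exponential law for the trace, and a phase transition at $\tau=0$. He also proposed the value $1.9133\ldots$ for the entropy in the limit of a small disk. These conclusions were derived from an approximate zeta function, without control of the error.

Rigorous work has since given exponential bounds on the number of periodic orbits [2–4]. For finite horizon, measures of maximal entropy were constructed for the map [5] and the flow [6] under a condition of sparse recurrence to tangencies. Climenhaga and Day recently removed that condition for the map [7]. Equilibrium states of the map for the geometric weights are treated in [8].

Analytic continuation and prime orbit theorems are known for open billiards in which no scatterer shadows another [9,10], and for smooth surface diffeomorphisms [11]. To our knowledge they have not been proved for any Sinai billiard; see the introductions of [6] and [12]. Here we prove them for all Sinai billiards.

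The main observation is that the itineraries bordering on a tangency form a staircase: in each of them, one half essentially determines the other. They therefore carry exponentially little weight, and away from them itineraries can be joined freely. The staircase is a rigorous relative of the pruning front [13]. Gluing copies of the table is an idea of Burago, Ferleger and Kononenko [4]. Inducing on good returns follows Young [14], and the use of constraints of small entropy follows Buzzi [15] and Pavlov [16].

Section 2 states the results and treats zeta functions of graphs. Section 3 constructs a graph for the billiard. Section 4 completes the proofs.

## 2 Theory

### 2.1 Traces and zeta functions

The table is the torus $\mathbb R^2/\mathbb Z^2$ minus finitely many disjoint convex scatterers, with $C^3$ boundaries of curvature $K>0$. The horizon is *finite* if the free flights are bounded. The collision map is $F$.

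An orbit is *regular* if it never touches a scatterer tangentially. The index $p$ runs over the oriented primitive regular periodic orbits, with periods $T_p$ and expanding eigenvalues $\Lambda_p$. Orbits without collisions are excluded. With $s=ik$, the trace and the zeta function of [1] are

$$\operatorname{tr}\mathcal L_\tau^t=\sum_pT_p\sum_{n\ge1}\frac{|\Lambda_p|^{n\tau}\,\delta(t-nT_p)}{|(1-\Lambda_p^n)(1-\Lambda_p^{-n})|},$$

$$Z_\tau(s)=\prod_p\prod_{m\ge0}\left(1-|\Lambda_p|^{\tau-1}\Lambda_p^{-m}e^{-sT_p}\right)^{m+1}.\tag{1}$$

We take these formulas as definitions. The Laplace transform of the trace is $Z_\tau'/Z_\tau$.

**Theorem 1.** *Let $0<\tau\le1$, or let $\tau=0$ and the horizon be finite. There are $P=P(\tau)$ and $\varepsilon>0$ such that (1) converges absolutely for $\operatorname{Re}s>P$ and extends holomorphically to $\operatorname{Re}s>P-\varepsilon$. Its only zero in $\operatorname{Re}s\ge P$ is a simple zero at $P$. For every $a>0$,*

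$$\lim_{t\to\infty}\frac1a\int_t^{t+a}e^{-Pu}\operatorname{tr}\mathcal L_\tau^u\,du=1.\tag{2}$$

*Moreover $P(0)=0$, and $P(\tau)\ge c\tau$ with $c>0$ depending only on the table.*

**Theorem 2.** *For every Sinai billiard, with $h=P(1)$,*

$$\#\{p:T_p\le t\}\sim\frac{e^{ht}}{ht}.$$

*If the horizon is finite, there are $h_*,\varepsilon>0$ such that $F^n$ has $e^{h_*n}+O(e^{(h_*-\varepsilon)n})$ regular fixed points.*

The last two results concern the table of [1], a single disk of radius $R<1/2$, with periodic boundary conditions. For any $\tau\le1$ let $P(\tau)$ be the abscissa of convergence of $\sum_p|\Lambda_p|^{\tau-1}e^{-sT_p}$. This agrees with the notation of Theorem 1.

**Theorem 3.** *For the disk, $P(\tau)=0$ for all $\tau\le0$. At $\tau=0$ the function $P$ is continuous but not differentiable.*

**Theorem 4.** *Let $h_0$ be the positive root of*

$$\sum_{q\in\mathbb Z^2\ \mathrm{primitive}}\frac1{e^{h_0|q|}+1}=1.\tag{3}$$

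*Then $h_0-Ce^{-c/R}\le h(R)\le h_0/(1-2R)$ for small $R$.*

The corresponding equation in [1] lacks the $+1$ in the denominator, so its root $1.9133\ldots$ is too large. Summing the first terms of (3) by hand gives $1.83<h_0<1.84$.

### 2.2 The zeta function of a graph

Consider a strongly connected directed graph with finitely many vertices and countably many edges. Let $T$ and $U$ be real functions on its bi-infinite paths, with $\inf T>0$. Assume that, for some $\vartheta<1$ and all $k\ge0$, they vary by at most $C\vartheta^k$ among paths sharing the edges $-k,\dots,k$. Assume also that

$$\sum_e\ \sup_{x:\,x_0=e}e^{-s_1T(x)-U(x)}<\infty.\tag{4}$$

The weight of a finite path is the supremum of the product of the factors $e^{-sT-U}$ along it. For real $s>s_1$, let $\rho(s)$ be the exponential growth factor of the total weight of paths with $k$ edges. It is log-convex, hence continuous.

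Let $Y_k(s)$ be the sum of the same products over the periodic paths of period $k$, and put $D(s)=\exp(-\sum_kY_k(s)/k)$.

**Lemma 1.** *Suppose that $\rho(P)=1$ for some $P>s_1$. Then $D$ extends holomorphically to a half-plane $\operatorname{Re}s>P-\varepsilon$ and has a simple zero at $P$. If $D(P+iy)=0$, then $y$ times the sum of $T$ around any closed path lies in $2\pi\mathbb Z$.*

*Proof.* This is the argument of Ruelle and Haydn [17, Ch. 10], adapted to countably many edges. By Sinai's lemma [17, Ch. 1] we may assume, after adding bounded coboundaries and increasing $\vartheta$, that $T$ and $U$ depend only on the future. The operator

$$\mathcal R_sf(x)=\sum_ee^{-(sT+U)(ex)}f(ex)$$

acts on bounded $\vartheta$-Hölder functions and is holomorphic for $\operatorname{Re}s>s_1$.

For real $s$ we use the Ruelle–Perron–Frobenius theorem [18, Ch. 2]. It says that $\rho(s)$ is a simple eigenvalue, with a positive eigenfunction and an eigenmeasure of full support, and that the paths with $k$ edges have total weight $O(\rho^k)$.

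For each finite path $w$, let $\chi_w$ be the indicator of its cylinder. Choose a point $x_w$ in the cylinder, the periodic one if $w$ is closed. Put $E_kf=\sum_{|w|=k}f(x_w)\chi_w$. With $\rho=\rho(\operatorname{Re}s)$, bounded distortion gives

$$Y_k=\sum_{|w|=k}(\mathcal R_s^k\chi_w)(x_w),\qquad\sum_{|w|=k}\|\mathcal R_s^k\chi_w\|\le C\rho^k,\qquad\|\mathcal R_s^k(1-E_k)\|\le C(\rho\vartheta)^k.$$

Since $\mathcal R_s^kE_k$ is compact, the essential spectral radius is at most $\rho\vartheta$. This is less than $1$ in a half-plane $\operatorname{Re}s>P-\varepsilon$.

Near a point of that half-plane, choose $\eta\in(\rho\vartheta,1)$ with no spectrum on $|z|=\eta$. Let $\Pi$ be the finite rank projection onto the spectrum outside this circle. Its contribution to $Y_k$ is

$$\operatorname{tr}(\Pi\mathcal R_s^kE_k)=\operatorname{tr}(\Pi\mathcal R_s^k)+O(\eta^k).$$

The contribution of $1-\Pi$ telescopes into a sum over paths $w$ with $m\le k$ edges. Each term is the difference of the values of $(1-\Pi)\mathcal R_s^k\chi_w$ at $x_w$ and $x_{w'}$, where $w'$ is $w$ without its last edge; for $m=1$ the second value is absent. The sum is $O(\sum_m\vartheta^m\eta^{k-m}\rho^m)=O(\eta^k)$.

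Thus $\exp(-\sum z^kY_k/k)$ equals $\det(1-z\Pi\mathcal R_s)$ times a nonvanishing holomorphic function, for $|z|<1/\eta$ and locally uniformly in $s$. Setting $z=1$ continues $D$. The zero at $P$ is simple because $\rho'(P)<0$.

If $D(P+iy)=0$, there is $f\ne0$ with $\mathcal R_{P+iy}f=f$. Then $|f|\le\mathcal R_P|f|$, and integration against the eigenmeasure gives equality. So $|f|>0$, and the phase of $e^{-iyT(ex)}f(ex)$ is that of $f(x)$. Going around a closed path proves the last claim. ∎

## 3 The Sinai billiard

### 3.1 Symbolic dynamics

Glue two copies of the table along their boundaries, and let $X$ be the universal cover of the resulting closed surface. It is a topological plane. The boundaries of the scatterers lift to disjoint lines, called *seams*, which divide $X$ into *tiles*. A regular orbit lifts to a *regular path*, which crosses a seam at each collision. Let $\Gamma$ be the group of symmetries of $X$ that cover the identity of the table.

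A *word* of $n$ flights is a sequence $(W_0,\dots,W_n)$ of seams crossed successively by some regular path, taken modulo $\Gamma$. A crossing has coordinates $(r,\varphi)$, where $r\in\mathbb R$ is arclength on the seam and $|\varphi|<\pi/2$ is the angle from the normal. Both increase to the right.

Consider a disk bounded by pieces of trajectories and seams, with interior angles $\alpha_i$. Cutting it along the seams and applying the Gauss–Bonnet formula to the flat pieces gives

$$\sum_i(\pi-\alpha_i)\ge2\pi+\int K\,dr,$$

where the integral is over the seam arcs in its boundary. For disks with at most four sides this has the following consequences.

- **(A)** A path does not meet itself and meets each seam at most once. Two different trajectories meet at most once.
- **(B)** Let two paths cross a seam at $(r,\varphi)$ and $(r',\varphi')$, with $r<r'$. If they meet beyond the seam, then $\varphi>\varphi'$. If they meet before it, then $\varphi<\varphi'$.
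- **(C)** The starting points of the flights from $W$ to $W'$ lie within one perimeter of each other. So do their end points.

By (C), only the identity of $\Gamma$ fixes both seams of a flight. Two words that overlap in a flight can therefore be joined in only one way. Again by (C), two words that abut at a seam can be joined into a word in at most three ways.

There are $O(d^4)$ one-flight words whose scatterers are at distance at most $d$. Indeed, there are $O(d^2)$ pairs of scatterers modulo translation. For each pair, the tangent lines to the $O(d)$ scatterers near the connecting segment cut the space of lines into $O(d^2)$ regions, and each region gives at most one word.

We use three classical facts. Let $l_{\min}$ be the shortest flight, $\lambda=1+2l_{\min}K_{\min}$ and $\theta=1/\lambda$.

- **Hyperbolicity** [19, §§2.11, 4.4]. In our coordinates $DF$ has positive entries, and $DF^n$ stretches vectors with $dr\,d\varphi\ge0$ by at least $c\lambda^n$. In reversed time the same holds with $\varphi$ replaced by $-\varphi$.
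- **Mixing** [19, §7.12], [20]. If $\gamma$ is an unstable curve and $\gamma'$ a stable curve, then for all large $n$ some point of $\gamma$ is carried into $\gamma'$ by $n$ regular flights. (Smooth pieces of the images of $\gamma$ and of the preimages of $\gamma'$ cross a fixed rectangle.) This holds for either kind of horizon.
- **Birkhoff's principle.** A regular periodic orbit, lifted to $\mathbb R^2$, is strictly shorter than any other curve with the same period vector that visits the same scatterers in the same order.

For the last fact, let $z_i$ be the collision points, $n_i$ the outer normals and $z_i'$ the competing points. Projecting the competing curve onto the flight directions gives $T'\ge T+\sum2\cos\varphi_i\langle z_i-z_i',n_i\rangle$. Each term is positive unless $z_i'=z_i$.

Let $C^+(W_0,\dots,W_n)$ be the open set of crossings of $W_0$ whose paths continue regularly through these seams. Define $C^-(W_{-n},\dots,W_0)$ likewise for the past. Write $x\le y$ if neither coordinate decreases from $x$ to $y$. Write $x\preceq y$ if $r$ does not decrease and $\varphi$ does not increase.

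**Lemma 2.** *If $x\le z\le y$ and $x,y\in C^+(W_0,\dots,W_n)$, then $z$ lies in this set too, and $|x-y|\le C\theta^n$. The same holds for $C^-$ and $\preceq$. Hence two regular paths with the same word on $[-n,n]$ cross $W_0$ at most $C\theta^n$ apart.*

*Proof.* Assume the three points are distinct. By (A) and (B) their paths do not meet beyond $W_0$. The paths of $x$ and $y$, with arcs of the seams, bound $n$ quadrilaterals that touch no other seam; the first may be a triangle.

The path of $z$ enters the first quadrilateral. It cannot cross the sides or return to $W_0$, so it reaches $W_1$. It does so transversally, since otherwise its straight continuation would have no exit. Repeating this gives $z\in C^+$.

The segment from $x$ to $y$ is therefore mapped by $F^n$ onto a monotone curve, whose length is bounded by (C). Hyperbolicity gives the estimate. Finally, any two points are comparable under $\le$ or under $\preceq$. ∎

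### 3.2 Weights

Fix $\tau\in[0,1]$ and put $\beta=1-\tau$. Along a regular path with flight lengths $l_j$, the curvature of a wave front obeys [19, Ch. 3]

$$B_j=b_j+\frac{2K_j}{\cos\varphi_j},\qquad b_{j+1}=\frac{B_j}{1+l_jB_j}\in[0,1/l_{\min}].\tag{5}$$

The logarithmic expansion during flight $j$ is $\psi_j=\log(1+l_jB_j)\ge\log\lambda$. On a periodic orbit, the periodic solution of (5) gives $\sum\psi_j=\log|\Lambda_p|$.

For a finite path $\xi$ and real $s$, take $b_0=0$ and put

$$\omega(\xi)=\exp\Big(-\sum_j(sl_j+\beta\psi_j)\Big).$$

The expansion $\exp\sum\psi_j$ is an affine function of $B_0$ with positive coefficients. Raising $b_0$ within $[0,1/l_{\min}]$ therefore increases it by a bounded factor, and

$$\omega(\xi\xi')\le\omega(\xi)\omega(\xi')\le C\omega(\xi\xi').\tag{6}$$

The *weight* $g(w)$ of a word is the supremum of $\omega$ over its regular paths. Let $S_n(s)$ be the total weight of the words of $n$ flights. It is finite for $s>0$, and for all $s$ if the horizon is finite. Since $S_{n+m}\le3S_nS_m$, the limit

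$$\Phi(s)=\lim_{n\to\infty}\frac1n\log S_n(s)$$

exists. It is convex, and $\Phi(s+a)\le\Phi(s)-al_{\min}$ for $a>0$.

The word of one period can be closed up in at most three ways, and each way gives at most one orbit, by Lemma 2. The periodic orbits with $n$ flights therefore satisfy

$$\sum_p|\Lambda_p|^{-\beta}e^{-sT_p}\le3S_n(s).\tag{7}$$

For a lower bound on $\Phi$, let $\mu$ be the normalized Liouville measure and $\bar l<\infty$ the mean free path. Foliate $C^+(w)$ by flat incoming fronts. The image of each front is a monotone curve of bounded length, so $\int_{C^+(w)}e^{\sum\psi_j}d\mu\le C$. Hence $CS_n\ge\int e^{\sum(\tau\psi_j-sl_j)}d\mu$, and Jensen's inequality gives

$$\Phi(s)\ge\tau\log\lambda-s\bar l.\tag{8}$$

Under the hypotheses of Theorem 1, $\Phi$ thus has a unique zero $P\ge\tau\log\lambda/\bar l$. From here to the end of Section 4.1 we assume only the following.

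**(H)** $\Phi(P)=0$, and either $P>0$, or $P=\tau=0$ and the horizon is finite.

Under (H) there is $\kappa<1$ such that $g(w)\le\kappa^n$ for all words of $n$ flights and all $s$ near $P$.

### 3.3 Pruning

A *limit path* of a word is a limit of regular paths having that word. A *window* of radius $\ell$ is a word $(W_{-\ell},\dots,W_\ell)$. We call it *critical* if at least one of the following holds:

- **(a)** some limit path is tangent to $W_0$, or touches a third seam between $W_0$ and $W_1$;
- **(b)** the scatterers of $W_0$ and $W_1$ are at distance at least $\ell$;
- **(c)** $\beta>0$, and some regular path with this word has $\cos\varphi_0\le\theta^{\ell/2}$.

A smaller window concentric with a critical window is critical.

Fix the central flight $(W_0,W_1)$, and describe a window by its past $u=(W_{-\ell},\dots,W_0)$ and its future $v=(W_1,\dots,W_\ell)$. The first seams of different pasts cut off disjoint half-planes, so the pasts are ordered from left to right. So are the futures.

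Windows satisfying (a) are of four types. The limit path has $\varphi_0=\pi/2$, or has $\varphi_0=-\pi/2$, or touches a seam on its left, or touches one on its right.

**Lemma 3.** *In any finite set of windows of one type, each pair $(u,v)$ has one of two properties: $v$ is an extreme element among the futures paired with $u$, or $u$ is an extreme element among the pasts paired with $v$.*

*Proof.* Let $\xi,\xi'$ be regular paths with windows $(u,v)$ and $(u',v')$, where $u<u'$ and $v\ne v'$.

If $v<v'$, the paths cross an even number of times. By (A) they are disjoint, with $\xi$ on the left. Keeping $\xi$ fixed and varying $\xi'$, we see that no limit path of $(u',v')$ touches a seam on the left during the central flight. Likewise no limit path of $(u,v)$ touches one on the right. So the two windows cannot be of the same touching type.

If $v>v'$, the paths cross exactly once. Whether this happens before, on or beyond $W_0$, we have $\varphi_0(\xi)>\varphi_0(\xi')$ by (B). Keeping one path fixed, we see that $\varphi_0$ stays away from $-\pi/2$ on $(u,v)$ and away from $\pi/2$ on $(u',v')$. So the two windows cannot be of the same grazing type.

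If $(u,v)$ had neither property, the set would contain pairs $(u,v_\pm)$ and $(u_\pm,v)$ with $v_-<v<v_+$ and $u_-<u<u_+$. Comparing $(u_-,v)$ with $(u,v_+)$ and with $(u,v_-)$ gives both configurations above, and one of them is excluded. ∎

For small $\epsilon>0$ choose $s_1<P$, close to $P$, with $\Phi(s_1)<\epsilon$. Then $S_n(s_1)\le Ae^{\epsilon n}$ for some $A\ge1$. In the next two lemmas all weights are taken at $s_1$.

**Lemma 4.** *The critical windows of radius $\ell$ have total weight at most $C_1e^{-c\ell}$, where $c>0$ does not depend on the small number $\epsilon$.*

*Proof.* Split the window into $u$, the central flight and $v$.

By Lemma 3, each window in (a) can be charged to one of its halves, with boundedly many windows charged to each half. The other half has weight at most $\kappa^{\ell-1}$. These windows contribute $O(e^{\epsilon\ell}\kappa^\ell)$.

In (b) and (c) the two halves contribute $O(e^{2\epsilon\ell})$. In (b) the sum over central flights is $O(e^{-P\ell/4})$; for finite horizon it is empty when $\ell$ is large. In (c), Lemma 2 gives $\cos\varphi_0\le C\theta^{\ell/2}$ for every path of the window. By (5) the central flights then contribute $O(\theta^{\beta\ell/2})$. ∎

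### 3.4 Good times

Let $L$ be a large integer. A time $t$ is *good* for a finite or infinite word if $[t-L,t+L]$ lies within the word but within none of its critical windows.

**Lemma 5.** *We can fix $\epsilon<\log\lambda$ and $L$ so that, for some $c'>0$:*

1. *for each $k$, the words of $n$ flights with at most $k$ good times have total weight $O(e^{-c'n})$;*
2. *the periodic orbits with $n$ flights and no good time contribute $O(e^{-c'n})$ to (7).*

*Proof.* In the first case, all but $2L+k$ of the times are covered by critical windows of radius at least $L$. By Vitali's covering lemma, a disjoint subfamily covers at least a third of these times. Its radii sum to at least $(n-2L-k)/9$.

In the second case let $n\ge2L$. If there is a critical window of radius $\lfloor n/2\rfloor$, use it alone. Otherwise apply Vitali's lemma on the circle $\mathbb Z/n\mathbb Z$. Either way, a suitable period contains disjoint critical windows with radii at least $L$ and summing to at least $n/9$.

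There are $m\le n/2L$ windows. For fixed positions, the total weight of the words is at most

$$3^{2m}A^{m+1}C_1^m\,e^{\epsilon n}\,e^{-c(n-2L-k)/9}.$$

The number of choices of positions is at most $\sum_{m\le n/2L}\binom{n+1}{2m}$. Fix $\epsilon<\min(c/54,\log\lambda)$. For large $L$, both this number and the prefactor are $O(e^{\epsilon n})$. The claims follow with $c'=c/18$. ∎

Good times have three further properties.

**(G1)** Let $t<t'$ be good. The good times between them are those of the subword on $[t-L,t'+L]$. Indeed, a critical window that spoils an intermediate time contains neither $[t-L,t+L]$ nor $[t'-L,t'+L]$, so it lies in the subword.

Conversely, suppose a word consists of two parts overlapping in $[t-L,t+L]$, and $t$ is good in each. Then its good times are those of the two parts. This is because a critical window containing $[t-L,t+L]$ could be shrunk concentrically until it lay in one part and still contained that interval.

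**(G2)** If $t\le t'$ are good, each $i\in[t,t']$ is the centre of a noncritical window of radius $L+\min(i-t,t'-i)$. So every limit path of the word on $[t-L,t'+L]$ is regular from $W_t$ to $W_{t'}$.

**(G3)** Call a good time $t$ *inner* if it is at least $7L$ from the ends of the word. Then for $|i-t|\le3L$, the window with centre $i$ and radius $L+|i-t|$ is not critical. By (b), the word on $[t-3L,t+3L]$ belongs to a fixed finite set. By (a), all its limit paths are regular on $[t-L,t+L]$.

In particular, the word $a$ on $[t-L,t+L]$ belongs to a finite set $V$. Write $C^\pm(a)$ for the sets defined by its two halves. By compactness there is a uniform $\delta>0$ such that the $\delta$-neighbourhood of the crossing at time $t$ lies in $C^-(a)\cap C^+(a)$. Also, the weights of these $2L$ flights are bounded above and below.

### 3.5 An exact graph

A *u-arc* for $a\in V$ is a compact $C^1$ arc of positive slope in $C^-(a)$ that meets $C^+(a)$ and has both ends outside it. An *s-arc* is defined in the same way, with negative slope and with $C^+$ and $C^-$ exchanged.

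**Lemma 6.**

1. *Every u-arc for $a$ meets every s-arc for $a$.*
2. *Let $0$ and $n$ be good in $(W_{-L},\dots,W_{n+L})$. Let $\gamma\subset C^-(W_{-L},\dots,W_0)$ be a compact arc of positive slope that meets $C^+(W_0,\dots,W_{n+L})$ and has both ends outside it. Then $F^n$ maps a subarc of $\gamma$, along this word, onto a u-arc for the last $2L$ flights. The time-reversed statement also holds.*

*Proof.* (1) Let the u-arc $\gamma$ have ends $x_1\le x_2$, and the s-arc $\gamma'$ have ends $y_1\preceq y_2$. By Lemma 2, no point of $\gamma'$ is $\le x_1$ or $\ge x_2$, and no point of $\gamma$ is $\preceq y_1$ or $\succeq y_2$.

If $\gamma'$ lay entirely to the right of $\gamma$, we would have $y_1\ge x_2$ or $x_2\preceq y_1$. Similarly it cannot lie entirely to the left. So the $r$-ranges overlap. The same exclusions put $\gamma'$ above $\gamma$ at the left end of the overlap and below it at the right end. Hence the arcs meet.

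(2) By Lemma 2, $\gamma\cap C^+(W_0,\dots,W_{n+L})$ is an open subarc. Its ends define limit paths, which are regular up to $W_n$ by (G2). So $F^n$ maps its closure onto a compact arc of positive slope in $C^-(W_{-L},\dots,W_n)$. The interior of this arc lies in $C^+(W_n,\dots,W_{n+L})$, and its ends do not. ∎

We now define a graph $G$. Its vertices are the words of $V$ that have a u-arc. An edge from $a$ to $b$ is a word $(W_{-L},\dots,W_{n+L})$, $n\ge1$, such that:

- it begins with $a$ and ends with $b$;
- its good times are exactly $0$ and $n$;
- $C^+(W_0,\dots,W_{n+L})$ contains an s-arc for $a$.

**Lemma 7.**

1. *There is $N$ with the following property. If $t<t'$ are consecutive good times of a word that has inner good times $\le t-N$ and $\ge t'+N$, then the subword on $[t-L,t'+L]$ is an edge.*
2. *Every finite path in $G$ spells a word. Every bi-infinite path spells the itinerary of exactly one regular trajectory, whose good times are the visits to the vertices.*

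*Proof.* (1) Take a regular path with this word. Through its crossing at the earlier inner good time, draw a centred segment of slope $1$ and length $\delta$. By (G3) and Lemma 2, it satisfies the hypothesis of Lemma 6(2) once $C\theta^N<\delta/2$. This gives u-arcs at $t$ and $t'$. The reversed argument, started at the later inner good time, gives the required s-arc.

(2) Start from a u-arc for the first vertex. By Lemma 6(1) it meets the s-arc of the first edge. Lemma 6(2) then produces a u-arc for the second vertex whose points have the prescribed past. Induction proves the first claim.

For a bi-infinite path, regular paths realizing longer and longer subwords converge to a unique limit, by Lemma 2. Its good times are as claimed by (G1), and it is regular by (G2). ∎

Consequently, *the primitive closed paths of $G$ correspond one to one to the orbits $p$ that have a good time.*

It remains to check distortion.

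**Lemma 8.** *Let two regular paths share a word on $[t-L,t'+L]$, with $t$ and $t'$ good. Let their values of $b_t$ be arbitrary in $[0,1/l_{\min}]$. For $t\le i<t'$ and $m=\min(i-t,t'-i)$,*

$$|l_i-l_i'|+\beta|\psi_i-\psi_i'|\le C\theta^{m/2}.$$

*Proof.* By Lemma 2, the quantities $l_j$, $K_j$ and $\cos\varphi_j$ differ by $O(\theta^{m-(i-j)})$ for $t\le j\le i$. Write $b_{j+1}=(l_j+1/B_j)^{-1}$. This is a Lipschitz function of those three quantities, and its derivative in $b_j$ is at most $\theta^2$. Hence $|b_i-b_i'|\le C\theta^m$.

If $\beta>0$, then (G2) and (c) give $\cos\varphi_i>\theta^{(L+m)/2}$ on both paths. So $\log\cos\varphi_i$, and with it $\log B_i$, differs by $O(\theta^{m/2})$. ∎

On a bi-infinite path of $G$, let $T$ and $U$ be the sums of $l_j$ and $\beta\psi_j$ between the two good times of the zeroth edge. Here $b_j$ is determined by the infinite past. Lemma 8 gives the variation bounds of Section 2.2. By (6) and (G3), $e^{-s_1T-U}\le Cg(e)$ on the edge $e$. An edge has only two good times, so Lemma 5 gives (4).

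## 4 Proofs of the results

### 4.1 The leading zero

**All closed paths lie in one component.** Let $p$ and $q$ be periodic orbits with good times. By mixing, there is a regular trajectory asymptotic to $p$ in the past and to $q$ in the future. Its flights are bounded and stay away from tangency, so by Lemma 2 its critical windows have bounded radii. Its good times are therefore those of $p$ in the far past and those of $q$ in the far future.

By Lemma 7, this trajectory gives a path in $G$ from $p$ to $q$. So all closed paths lie in one strongly connected component $G_0$. Let $\rho(s)$ be its growth factor, with $\rho=0$ if there is no closed path.

**This component has $\rho(P)=1$.** Different paths spell different words, and $\sum_nS_n(s)$ converges for $s>P$. Hence $\rho(P)\le1$.

Suppose that $\rho(P)<1$, and choose $s\in(s_1,P)$ with $\rho(s)<1$. Put $k=7L+N+1$. By Lemma 5, the words with at most $2k$ good times have finite total weight.

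In any other word, let $t$ be the $k$-th good time from the start and $t'$ the $k$-th from the end. The word is determined by three overlapping parts:

- the part up to $t+L$, which has $k$ good times;
- the part on $[t-L,t'+L]$, which is a path of $G$ by Lemma 7;
- the part from $t'-L$ on, which has $k$ good times.

The first and last parts have summable weights by Lemma 5. A path of $G$ has at most $|V|$ edges outside $G_0$, so the middle parts have summable weights by Lemmas 5 and 8 and the choice of $s$. By (6) and (G3), the weight of the word is at most a constant times the product of the three weights. So $\sum_nS_n(s)<\infty$, which contradicts $\Phi(s)>0$.

**The periods lie in no lattice.** If $G_0$ were a single cycle, we would have $\rho(P)\le\kappa<1$. So some vertex has two different first-return loops $A$ and $B$. By (G1), the paths $A^\infty$ and $BA^\infty$ spell different sequences of seams, and the same holds backwards. Fix $m$ so large that these differences show within $m$ loops.

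For $Y,Y'\in\{A,B\}$ consider the closed path

$$p_{YY'}=A^nYA^mY'A^n.$$

Lift the four orbits through the same seams at the base vertex. The left-to-right order of their futures depends only on $Y$, and that of their pasts only on $Y'$. In one of the pairs $(p_{AA},p_{BB})$ and $(p_{AB},p_{BA})$ the two orders are therefore opposite. Call that pair $(p,q)$. The two lifts cross somewhere between the first seams at which they differ.

Starting at the crossing, go once around $p$ and then once around $q$. This curve has a corner, and it visits the same scatterers as the orbit of the concatenated closed path $pq$. Birkhoff's principle gives $T_{pq}<T_p+T_q$.

On the other hand, all three orbits follow $A^n$ on both sides of each junction. By Lemma 8,

$$0<T_p+T_q-T_{pq}\le C\theta^{n/2}.$$

Since $n$ is arbitrary, the periods of closed paths lie in no discrete subgroup of $\mathbb R$.

**Conclusion.** In (1), the factors with $m=0$ whose orbits have a good time multiply to the function $D(s)$ of $G_0$. The other factors with $m=0$ converge absolutely for $\operatorname{Re}s>s_1$, by Lemma 5. So do the factors with $m\ge1$, by (7) and $\epsilon<\log\lambda$. None of these remaining factors vanishes there.

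Lemma 1 now gives the continuation of $Z_\tau$, the simple zero at $P$, and the absence of other zeros on $\operatorname{Re}s=P$. Absolute convergence for $\operatorname{Re}s>P$ follows from (7).

The trace is a positive measure, so the Wiener–Ikehara theorem [17, Ch. 6] gives

$$\int_0^te^{(1-P)u}\operatorname{tr}\mathcal L^u_\tau\,du\sim e^t.$$

Subdividing $[t,t+a]$ into short intervals yields (2). Together with (8), this proves Theorem 1 except for the value of $P(0)$.

### 4.2 Unit weight, $\tau=0$

Let $\tau=0$, with either kind of horizon, and suppose that $\Phi$ has a zero $P>0$. Then (H) holds, so $\rho(P)=1$.

A finite subgraph of $G_0$ codes a compact invariant set near which $F$ is smooth. On this set, Ruelle's inequality bounds the entropy of every invariant measure by its Lyapunov exponent. By Abramov's formula, the entropy per edge is then at most the mean of $U$. The variational principle shows that the subgraph has growth factor at most $e^{-Pl_{\min}}$ at $s=P$.

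But $\rho$ is the supremum of the growth factors of the finite subgraphs [18, §2.1], which is a contradiction. Hence $\Phi(s)<0$ for all $s>0$. For finite horizon, (8) now gives $P(0)=0$. This completes the proof of Theorem 1. ∎

*Proof of Theorem 3.* By (7), the above gives $P(0)\le0$, and so $P(\tau)\le0$ for $\tau\le0$.

Consider the orbit that runs from the top of the disk at $(0,0)$ to the bottom of the disk at $(n,1)$, and on to the top of the disk at $(2n,0)$. It is regular and periodic, with $T_p\ge2n$. By (5), $|\Lambda_p|\le Cn^4$. These orbits alone make the series diverge for every $s<0$. So $P(\tau)=0$ for $\tau\le0$.

By Hölder's inequality $P$ is convex, hence continuous at $0$. Its left derivative there is $0$, while its right derivative is at least $\log\lambda/\bar l$ by (8). ∎

### 4.3 Topological entropy, $\tau=1$

*Proof of Theorem 2.* Section 4.1 applies equally to the factor $\prod_p(1-e^{-sT_p})$ of $Z_1$. The Wiener–Ikehara theorem gives $\sum_{nT_p\le t}T_p\sim e^{ht}/h$. The first claim follows by the usual partial summation [17, Ch. 6].

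For finite horizon, repeat the construction with the weight $e^{-sn}$ for a path of $n$ flights. Then $\Phi(s)=h_*-s$, where $h_*\ge\log\lambda$ is the growth rate of the number of words. Only the argument that the periods lie in no lattice has to be replaced.

Take a point of period $k$ at which time $0$ is good, and apply mixing to its local unstable and stable manifolds. As in Section 4.1, we obtain closed paths whose numbers of flights take every value modulo $k$. So these numbers have greatest common divisor $1$.

Let $N_n$ count the regular fixed points of $F^n$, and put $z=e^{-s}$. By Lemmas 1 and 5, $\exp(-\sum N_nz^n/n)$ is holomorphic in a disk of radius greater than $e^{-h_*}$. After shrinking the disk slightly, its only zero there is a simple zero at $e^{-h_*}$. Cauchy's estimate for the logarithmic derivative gives the second claim. ∎

*Proof of Theorem 4.* A periodic orbit gives a cyclic sequence of lattice vectors $q_i$ joining the centres of successive disks. By Birkhoff's principle, the sequence determines the orbit. Each $q_i$ is primitive, since otherwise an intermediate disk blocks the flight.

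There is one more restriction: $q_{i+1}\ne q_i$. At a regular reflection on the disk at $0$ with outer normal $n$, the previous and the next collision points both satisfy $\langle z,n\rangle>R$. If they lay on the disks at $-q$ and $q$, then both $\langle q,n\rangle$ and $-\langle q,n\rangle$ would be positive.

For $s>0$ put $x_q=e^{-s|q|}$ and $H(s)=\sum_qx_q/(1+x_q)$, so that $H(h_0)=1$. Sequences with $q_{i+1}\ne q_i$ are weighted by the matrix $J_{qq'}=(1-\delta_{qq'})x_{q'}$. The vector $v_q=1/(1+x_q)$ has entries in $[1/2,1]$ and satisfies

$$(Jv)_q=v_q+H(s)-1.\tag{9}$$

For $s>h_0$ this gives $Jv\le H(s)v$ with $H(s)<1$, so the sum over all sequences converges. Since $T_p\ge(1-2R)\sum|q_i|$, we obtain $h(R)\le h_0/(1-2R)$.

Conversely, let $M=1/(5R)$, and take a cyclic sequence of primitive vectors with $|q_i|\le M$ and $q_{i+1}\ne q_i$. We realize it by minimizing length, as in [21]. Two estimates are needed, and both follow from the integrality of cross products:

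- the segment $[0,q_i]$ is at distance at least $1/M>2R$ from every other lattice point;
- the segment $[-q_i,q_{i+1}]$ is at distance at least $1/(2M)>2R$ from the origin.

Take the shortest periodic polygon with vertices in the prescribed disks. By the second estimate, no disk meets the segment joining the neighbouring vertices, so each vertex is a nontangential reflection. By the first, the flights avoid all other disks. The polygon is thus a regular orbit, and $T_p\le\sum|q_i|$ by comparison with the polygon of centres.

Let $h_M$ be the root of (3) with the sum restricted to $|q|\le M$. By (9), the restricted matrix has spectral radius $1$ at $s=h_M$. Hence $h(R)\ge h_M$. The omitted terms of (3) are exponentially small in $M$, so $h_0-h_M=O(e^{-c/R})$. ∎

## 5 Discussion

The exponential law for $\tau>0$ and the phase transition predicted in [1] hold for the exact zeta function. The independence assumed there has a rigorous substitute: itineraries can be joined freely at good times, and long stretches without a good time carry exponentially small weight.

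Successive flights do not become independent even as $R\to0$, because a lattice vector can never be repeated immediately. At $\tau=1$ short flights dominate, so this rule lowers the limiting entropy. That limit was also studied in [4]; equation (3) gives its value.

Several questions remain open. We have not proved the $1/t$ approach of the trace to unity that [1] predicts for $\tau=0$ and infinite horizon, nor described the branch cuts behind it. Our estimate for long flights needs $P>0$ in that case. An error term in the prime orbit theorem for the flow would require bounds on $\mathcal R_s$ for large $\operatorname{Im}s$. Finally, grazing periodic orbits, whose contribution to the flat trace is studied in [12], are not included in our sums.
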